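# Haldane's expansion for all correlation functions of the Sine$_\beta$ process

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\beta>0$ and $n\ge2$ we prove the complete large-distance expansion of the $n$-point correlation function of Sine$_\beta$. All amplitudes are explicit, and the error is uniform in terms of the smallest distance between the points. The amplitudes are evaluated using symmetric functions, as in Dehaye's work on joint moments of characteristic polynomials. The expansion and its error terms come from a Knizhnik–Zamolodchikov system satisfied by such moments.

## 1. Introduction

Fix $\beta>0$ and put $\alpha=2/\beta$, $\kappa=\beta/2$. The circular $\beta$-ensemble C$\beta$E$_N$ consists of $N$ points $\zeta_i$ on the unit circle $\mathbb T$, with density proportional to $\prod_{i<k}|\zeta_i-\zeta_k|^\beta$. Their angles, multiplied by $N$, converge in law to the Sine$_\beta$ process [KS], which has intensity $1/2\pi$. Let $\rho_n$ be its $n$-point correlation function.

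Haldane's theory of one-dimensional quantum fluids [H], applied to the log-gas by Forrester [F1], predicts that $\rho_2(0,x)$ has an expansion whose $k$-th harmonic decays like $x^{-4k^2/\beta}\cos kx$. Gangardt and Kamenev [GK] predicted the amplitudes by the non-rigorous replica method.

### Previous results

- For $\beta=1,2,4$ there are classical closed formulas. For even $\beta$, Forrester proved the expansion of $\rho_2$ [F2, Prop. 13.2.4]. Integral formulas for rational $\beta$ are due to Ha [Ha] and Okounkov [O].
- For general $\beta$, Qu and Valkó [QV] proved $4\pi^2\rho_2(0,x)-1=O(x^{-\beta/2}+x^{-4/\beta})$. Dumaz and Malvy [DM] proved polynomial decay of averaged truncated correlations of every order.
- Assiotis [A] found the leading term of $4\pi^2\rho_2(0,x)-1$. It is $-2\alpha x^{-2}$ for $\beta<2$ and $2\Gamma(1+\alpha)^2x^{-2\alpha}\cos x$ for $\beta>2$. He lists two problems as open: the complete expansion of $\rho_2$ for arbitrary $\beta$, and pointwise asymptotics of higher correlations.
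- Chhaibi, Méliot, Najnudel and Nikeghbali [CMNN] proved leading-order Fisher–Hartwig asymptotics for C$\beta$E$_N$. They announce an unpublished manuscript on large-distance expansions, including connected three- and four-point terms. I have not seen that manuscript.

### The result

We solve both problems stated in [A]. Let $\mathcal L=\{m\in\mathbb Z^n:\sum m_j=0\}$ and $|m|^2=\sum m_j^2$. Put
$$R(x)=\min_{j\ne l}|x_j-x_l|,\qquad W_m(x)=\prod_{j<l}|x_j-x_l|^{2\alpha m_jm_l},\qquad d_k=\prod_{j=1}^{k}\frac{\Gamma(1+j\alpha)}{\Gamma(1-(j-1)\alpha)}.$$

**Theorem 1.** *Let $\beta>0$ and $n\ge2$. The function $\rho_n$ is smooth off the diagonals. For every integer $K\ge1$, uniformly in $R(x)\ge1$,*
$$(2\pi)^n\rho_n(x)=\sum_{\substack{m\in\mathcal L\\ \alpha|m|^2<K}}\Big(\prod_{j=1}^nd_{|m_j|}\Big)e^{im\cdot x}\,W_m(x)\sum_{k=0}^{K-1}T_{m,k}(x)+O\big(R(x)^{-K}\big).$$
*Here $T_{m,k}$ is a homogeneous polynomial of degree $k$ in the variables $1/(x_j-x_l)$, with coefficients polynomial in $\alpha$ and $m$. It is computed by the finite recursion (17). In particular*
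$$T_{m,0}=1,\qquad T_{m,1}=2i\alpha\sum_{j<l}\frac{(m_j-m_l)(1+\alpha m_jm_l)}{x_j-x_l}.$$

**Corollary 2.** *As $x\to+\infty$ there is a complete asymptotic expansion*
$$4\pi^2\rho_2(0,x)\sim1-\frac{2\alpha}{x^2}+\frac{12\alpha(1-\alpha)^2}{x^4}+\cdots+2\sum_{k\ge1}\frac{d_k^2}{x^{2\alpha k^2}}\Big(\cos kx-4\alpha k(1-\alpha k^2)\frac{\sin kx}{x}+\cdots\Big).$$

For irrational $\beta$ every harmonic occurs. If $\beta/2=p/q$ in lowest terms, exactly the harmonics $k\le p$ occur. As a check, at $\beta=4$ we obtain
$$1+\frac\pi2\Big(\frac{\cos x}x-\frac{\sin x}{x^2}\Big)-\frac1{x^2}+\frac{3+\cos2x}{2x^4}+\cdots,$$
in agreement with the classical formula.

### Method

Let $Z$ be the characteristic polynomial. For $\beta=2$, Dehaye [D] computes $\mathbb E|Z|^{2k}(Z'/Z)^r$. He expands the powers of $Z$ by the dual Cauchy identity, following [BG], and the logarithmic derivative in power sums. Orthogonality leaves only partitions containing a rectangle. The rectangle contributes a product of gamma functions, and the remaining factor is rational.

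We write $\rho_n$ as a sum of joint moments of $Z$ and a randomly weighted logarithmic derivative, and in two steps use similar expansions with Jack polynomials. The dual Cauchy identity evaluates the moments with nonnegative exponents (Lemma 8). The coefficient of the rectangle $(k^N)$ in the power sum $p_{kN}$ gives $d_k$ (Proposition 10).

To transport these evaluations we use our main tool, the differential system of Section 4. For $n=2$, related moment equations appear in [QV, LQVV], the limiting form of (6) is in [LQVV], and [A] uses a uniform Fourier bound and a first-order diagonalization. Lemma 9 is modelled on Teschner's argument in Liouville theory [T].

## 2. Preliminaries

We quote four results.

**(A) Random polynomials** [KN]. Let $\eta,\gamma_1,\dots,\gamma_{N-1}$ be independent, with $\eta$ uniform on $\mathbb T$ and $\gamma_k$ of density proportional to $(1-|\gamma|^2)^{\kappa k-1}$ on the unit disc. Set $\Phi_0=1$, $\Psi_0=z$ and
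$$\Phi_k=\Phi_{k-1}+\gamma_k\Psi_{k-1},\qquad\Psi_k=z(\Psi_{k-1}+\bar\gamma_k\Phi_{k-1}).$$
Each $\Phi_k$ has no zeros in the closed disc, and $\Psi_k/\Phi_k$ is a finite Blaschke product. Write $\Phi=\Phi_{N-1}$, $\Psi=\Psi_{N-1}$ and $B=\eta\Psi/\Phi$. Then $\Phi(0)=1$ and $\Psi(z)=z^N\overline{\Phi(1/\bar z)}$.

The Killip–Nenciu theorem, expressed through the Schur algorithm, says that
$$\frac{1+B(z)}{1-B(z)}=\sum_{i=1}^Nw_i\frac{\zeta_i+z}{\zeta_i-z},\tag{1}$$
where $(\zeta_i)$ is C$\beta$E$_N$ and $(w_i)$ is an independent Dirichlet$(\kappa,\dots,\kappa)$ vector. Consequently
$$Z(z):=\prod_i(1-z\bar\zeta_i)=\Phi-\eta\Psi,\qquad\frac\Phi Z=\frac1{1-B}=\sum_i\frac{w_i}{1-z\bar\zeta_i}.\tag{2}$$
With equal weights the last sum would be $1-zZ'/(NZ)$.

**(B) Zeros** [KK]. The zeros $v_1,\dots,v_{N-1}$ of $\Psi(z)/z$ have density proportional to $\prod_{j,k}(1-v_j\bar v_k)^{\kappa-1}\prod_{j<k}|v_j-v_k|^2$ on the polydisc.

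**(C) Bounded correlations.** By [AN, Prop. 3.5], for $z_j\in\mathbb T$,
$$\mathbb E\prod_{j\le k}|Z(z_j)|^\beta\le C_kN^{k\kappa}\prod_{j<l}|z_j-z_l|^{-\beta}.$$
The normalizing constant of C$\beta$E$_N$ is $(2\pi)^N\Gamma(1+N\kappa)/\Gamma(1+\kappa)^N$. Hence its angular correlation functions satisfy $\rho_k^N=O(N^k)$ uniformly.

**(D) Jack polynomials** [M, VI.10]. The polynomials $P_\lambda^{(\alpha)}$ have nonnegative coefficients. Let $c_\lambda=\prod(\alpha\,\mathrm{arm}+\mathrm{leg}+1)$ and $c'_\lambda=\prod(\alpha\,\mathrm{arm}+\mathrm{leg}+\alpha)$, with products over the boxes of $\lambda$. Then
$$\prod_{i,j}(1+x_iy_j)=\sum_\lambda P^{(\alpha)}_\lambda(x)P^{(\kappa)}_{\lambda'}(y),\qquad\prod_{i,j}(1-x_iy_j)^{-\alpha}=\sum_\lambda\frac{c'_\lambda}{c_\lambda}P^{(\kappa)}_{\lambda'}(x)P^{(\kappa)}_{\lambda'}(y).\tag{3}$$
If $\lambda$ has more than $N$ parts then $P_\lambda^{(\alpha)}(\zeta)=0$. Otherwise
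$$\mathbb E\,P^{(\alpha)}_\lambda(\zeta)\overline{P^{(\alpha)}_\mu(\zeta)}=\delta_{\lambda\mu}\frac{c'_\lambda}{c_\lambda}\mathcal N_\lambda,\qquad\mathcal N_\lambda=\prod_{(i,j)\in\lambda}\frac{N+(j-1)\alpha-i+1}{N+j\alpha-i}.\tag{4}$$
The power sums expand as
$$p_k=k\alpha\sum_{|\lambda|=k}\frac{P^{(\alpha)}_\lambda}{c'_\lambda}\prod_{(i,j)\in\lambda\setminus\{(1,1)\}}\big((j-1)\alpha-i+1\big).\tag{5}$$

Throughout, $N\ge2$, and constants may depend on $\beta$ and $n$.

**Lemma 3.** *Let $p>0$.*

(a) *For $z\in\mathbb T$ the law of $\Phi(z)$ does not depend on $z$, and $\mathbb E|\Phi(z)|^{-1}<\infty$. For $|z|\le1$, $\mathbb E|\Phi(z)|^p\le N^{C_p}$.*

(b) *An arc of length $L/N$ contains no $\zeta_i$ with probability $O(L^{-p})$, uniformly in $N$.*

*Proof.* (a) On $\mathbb T$, rotation invariance of the $\gamma_k$ shows that $\Phi(z)$ has the law of $\prod(1+\gamma_k)$. We have $\mathbb E|1+\gamma_k|^{-1}<\infty$, and $\mathbb E|1+\gamma_k|^p=1+O(1/k)$ for even $p$. Subharmonicity extends the positive moment bound to the disc.

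(b) Write $\Psi_k/\Phi_k=e^{i\psi_k(\theta)}$ at $z=e^{i\theta}$. The phases are increasing, and
$$\psi_k=\psi_{k-1}+\theta-2\arg(1+\gamma_ke^{i\psi_{k-1}}).$$
Sum over $\lfloor N/2\rfloor\le k<N$. The increase of $\psi_{N-1}$ along the arc is at least $L/2$ plus a martingale with differences $O(|\gamma_k|)$. Since $\mathbb E|\gamma_k|^{2p}=O(k^{-p})$, Burkholder's inequality bounds each moment of this martingale uniformly in $N$. On an empty arc the increase is at most $2\pi$. Apply Markov's inequality. ∎

## 3. Correlations as sums of joint moments

Let $U\subset\mathbb T^n$ be the set of $n$-tuples of distinct points. Fix integers $s_j\ge0$. For $b\in\mathbb Z^n$ put $a_j=s_j-b_j$ and
$$Q_b(z)=\mathbb E\prod_j\Phi(z_j)^{a_j}\Psi(z_j)^{b_j}.$$
We sometimes include an *extra point* $z_0$ in the disc, with $s_0=1$ and $b_0\in\{0,1\}$. We regard $Q$ as a vector indexed by all $b$ with a given sum.

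Since $|\Psi|\le|\Phi|$ in the disc, with equality on $\mathbb T$, Lemma 3 gives $|Q_b|\le N^C$ with $C$ independent of $b$.

In this section $s=0$. Thus $Q_m=\mathbb E\prod B(z_j)^{m_j}$ for $m\in\mathcal L$. Write $\langle m\rangle=1+|m|$.

**Proposition 4.** *Let $\delta,p>0$. For all large $N$, uniformly over $m\in\mathcal L$ and over $z$ with $N|z_j-z_l|>\delta$ for $j\ne l$, we have $Q_m=O(\langle m\rangle^{-p})$. Moreover,*
$$(2\pi)^n\rho_n^N=\prod_{j=0}^{n-1}(N+j\alpha)\sum_{m\in\mathcal L}Q_m.\tag{6}$$

*Proof.* Write $B(z_j)=e^{i\psi_j}$ and $h_j=\cot(\psi_j/2)$. We first show that $\mathbb Ee^{i\xi\cdot h}=O(|\xi|^{-p})$ for each $p$ and all large $N$. By (1),
$$\xi\cdot h=\sum_iw_if(\zeta_i),\qquad f(\zeta)=-i\sum_j\xi_j\frac{\zeta+z_j}{\zeta-z_j}.$$
We may assume $|\xi_1|=\max|\xi_j|\ge1$. Put $L=|\xi_1|^{1/(6n)}$ and fix large integers $J,k$.

*Well-spaced points.* Let $I=\{\zeta\in\mathbb T:|\zeta-z_1|\le L/N\}$. Outside an event of probability $O(L^{2-k})$, the following both hold.

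- The arc $I$ contains at least $kJ(n+1)$ points. This is automatic for large $N$ if $I=\mathbb T$. Otherwise apply Lemma 3(b) to subarcs.
- No point in $I$ has $k-1$ other points within distance $1/(LN)$. This follows from (C) by a first moment bound.

Keeping every $k$-th point gives $J$ groups of $n+1$ points in $I$, with all mutual distances at least $1/(LN)$.

*Oscillation of $f$.* Let $u_0,\dots,u_n$ be one group. The residues of
$$(f(\zeta)-f(u_0))\prod_{l\ge2}(\zeta-z_l)\Big/\prod_{i=0}^n(\zeta-u_i)$$
sum to zero. Since $|u_i-z_l|\le(1+L/\delta)|z_1-z_l|$, this gives
$$|\xi_1|\le CL^{3n}N^{-1}\max_i|f(u_i)-f(u_0)|.$$
So there are $J$ disjoint pairs $(i,i')$, determined by $\zeta$, with $|f(\zeta_i)-f(\zeta_{i'})|\ge cN|\xi_1|^{1/2}$.

*Averaging the weights.* Condition on $\zeta$, on the $J$ sums $\sigma=w_i+w_{i'}$, and on the other weights. The ratios $w_i/\sigma$ are independent Beta$(\kappa,\kappa)$ variables. Their characteristic function is $O(|t|^{-\epsilon})$ with $\epsilon=\min(\kappa,1)$. Also
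$$\mathbb E\prod(N\sigma)^{-\epsilon}=\Big(\frac{\Gamma(2\kappa-\epsilon)}{\Gamma(2\kappa)}\Big)^J\frac{N^{-J\epsilon}\,\Gamma(N\kappa)}{\Gamma(N\kappa-J\epsilon)}=O(1).$$
Hence $\mathbb Ee^{i\xi\cdot h}=O(|\xi_1|^{-J\epsilon/2}+L^{2-k})$, as required.

*Decay of $Q_m$.* By Fourier inversion, $h$ has a density with uniformly bounded derivatives up to any prescribed order. The same then holds for $(\psi_j)$ on the region where every $\psi_j$ is at distance at least $\pi/2n$ from $2\pi\mathbb Z$. The law of $(\psi_j)$ is invariant under common rotations, because $\eta$ is uniform. Every point of the torus can be rotated into the interior of that region, so the bounds hold everywhere. The $Q_m$ are Fourier coefficients of this density, which proves their decay.

*The identity.* By (1), the probability measures $\sum_{k\in\mathbb Z}r^{|k|}B^k\,d\theta/2\pi$ converge weakly to $\mu=\sum w_i\delta_{\zeta_i}$ as $r\uparrow1$. Take $n$-th tensor powers and expectations. Averaging over $\eta$ leaves only $m\in\mathcal L$. Off the diagonals, $\mathbb E\mu^{\otimes n}$ has density $\mathbb E[w_1\cdots w_n]\rho_n^N$, and $\mathbb E[w_1\cdots w_n]=\prod_{j=0}^{n-1}(N+j\alpha)^{-1}$. Dominated convergence gives (6). ∎

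## 4. The differential system

Now $s$ is general and the extra point is allowed. On $\mathbb T$, $z\partial_z$ means $-i\partial_\theta$. Let $e_j$ be the unit vectors, and define
$$(A_{jl}Q)_b=\frac{a_jb_l\,(z_jQ_b-z_lQ_{b+e_j-e_l})+b_ja_l\,(z_lQ_b-z_jQ_{b-e_j+e_l})}{z_l-z_j}.$$
Note that $A_{jl}=-A_{lj}$.

**Proposition 5.** *We have*
$$z_j\partial_{z_j}Q=\Big(Nb_j+\alpha\sum_{l\ne j}A_{jl}\Big)Q.\tag{7}$$
*The operators $z_j\partial_{z_j}-Nb_j-\alpha\sum_{l\neq j}A_{jl}$ commute, identically in $N$.*

*Proof.* Write $\Phi=\sum c_kz^k$ and $\phi(v)=\Psi(v)/v=v^{N-1}+\sum_{l\le N-2}\phi_lv^l$, so that $\phi_l=\bar c_{N-1-l}$. By (B), the coefficients have density proportional to $\Delta^{\kappa-1}$, where $\Delta=\prod_j\Phi(v_j)$. They range over a bounded open set on whose boundary the resultant $\Delta$ vanishes.

*Integration by parts.* Define a complex vector field $D_z$, a combination of the $\partial/\partial\phi_l$, by
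$$D_z\Phi=0,\qquad D_z\phi(v)=z\,\frac{\Phi(z)\phi(v)-\phi(z)\Phi(v)}{v-z}.$$
The coefficient of $v^l$ in $\partial_{\phi_l}D_z\phi(v)$ is $-\sum_{k>l}c_kz^k$. Summing over $l$ gives $\operatorname{div}D_z=-z\Phi'(z)$. Also $D_zv_j=-(D_z\phi)(v_j)/\phi'(v_j)$, so Lagrange interpolation gives
$$D_z\log\Delta=z\phi(z)\sum_j\frac{\Phi'(v_j)}{(v_j-z)\phi'(v_j)}=-z\Phi'(z).$$
Thus $\operatorname{div}(\Delta^{\kappa-1}D_z)=-\kappa z\Phi'(z)\Delta^{\kappa-1}$. For smooth compactly supported functions $F$ of the coefficients, we obtain
$$\mathbb E[z\Phi'(z)F]=\alpha\,\mathbb E[D_zF],\qquad\mathbb E[(N\Psi(z)-z\Psi'(z))F]=\alpha\,\mathbb E[D'_zF].\tag{8}$$
The second identity is the conjugate of the first at $1/\bar z$, with $D'_z=z^N\overline{D_{1/\bar z}}$. The relation $\Psi(z)=z^N\overline{\Phi(1/\bar z)}$ gives $D'_z\Psi=0$ and
$$D_z\Psi(v)=D'_z\Phi(v)=k(z,v):=\frac{z\Phi(z)\Psi(v)-v\Psi(z)\Phi(v)}{v-z}.$$

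*The equation.* Let $F=\prod X_l^{a_l}Y_l^{b_l}$, evaluated at $X_l=\Phi(z_l)$ and $Y_l=\Psi(z_l)$. This is a bounded function of the coefficients. Let $\chi_\varepsilon=\chi(\Delta/\varepsilon)$, where $\chi$ is smooth, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. Applying (8) to $\chi_\varepsilon F_{X_j}$ and $\chi_\varepsilon F_{Y_j}$ gives
$$z_j\partial_{z_j}\mathbb E[\chi_\varepsilon F]=Nb_j\mathbb E[\chi_\varepsilon F]+\alpha\sum_l\mathbb E\big[\chi_\varepsilon k(z_j,z_l)(F_{X_jY_l}-F_{Y_jX_l})\big]+\text{error}.$$
The term $l=j$ vanishes. As $\varepsilon\to0$, the other terms converge to the right side of (7).

The error comes from $D_{z_j}\chi_\varepsilon$ and $D'_{z_j}\chi_\varepsilon$. For fixed $N$ these are bounded, by the formula for $D_z\log\Delta$, and they are supported on $\{\Delta\le2\varepsilon\}$. For $j\ge1$, $F_{X_j}$ and $F_{Y_j}$ are $O(|\Phi(z_j)|^{-1})$, and for $j=0$ they are bounded. By Lemma 3(a) the error tends to zero uniformly. This proves (7).

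*Commutativity.* Let $\mathfrak{sl}_2$ act on the monomials by $\mathsf e=X\partial_Y$, $\mathsf f=Y\partial_X$ and $\mathsf h=X\partial_X-Y\partial_Y$. Then $A_{jl}$ is the transpose of
$$\frac{z_j(\frac14\mathsf h_j\mathsf h_l+\mathsf e_j\mathsf f_l)+z_l(\frac14\mathsf h_j\mathsf h_l+\mathsf f_j\mathsf e_l)}{z_j-z_l}+\frac{s_js_l(z_j+z_l)}{4(z_l-z_j)}-\frac{\mathsf h_js_l-s_j\mathsf h_l}4.$$
The first term is the trigonometric $r$-matrix $r_{jl}$. By the classical Yang–Baxter equation, the Knizhnik–Zamolodchikov Hamiltonians $c\,\mathsf h_j+\sum_{l\ne j}r_{jl}$ commute for every constant $c$ [EFK, §3.8].

The sum $\sum\mathsf h_l$ is constant on our index set. So the remaining terms, together with $Nb_j=N(s_j-\mathsf h_j)/2$, only change $c$ and add scalars. Finally, antisymmetry and homogeneity give $z_l\partial_{z_l}A_{jl}=z_j\partial_{z_j}A_{lj}$. ∎

## 5. Separating the frequencies

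If the extra point is present, write $z_0=rz_1$ with $0\le r\le1$, and use the coordinates $r,z_1,\dots,z_n$. Put $\partial_j=z_j\partial_{z_j}$ and $H_j=b_j$, except that $H_1=b_0+b_1$ when the extra point is present. Then (7) reads
$$\partial_jQ=(NH_j+A_j)Q\qquad(1\le j\le n).$$
The terms $A_{01}$ and $A_{10}$ cancel in $A_1$. By continuity these equations therefore hold at $r=0$ and $r=1$ too. The equation in $r$ has the same form, with $\partial_0=r\partial_r$, $H_0=b_0$ and $A_0=\alpha\sum_lA_{0l}$.

A *block* is the set of indices with a given value $h$ of $(H_1,\dots,H_n)$. It has one element, or two if the extra point is present. We write $Q_h$ for the corresponding part of $Q$.

Let $u_{jl}=z_j/(z_l-z_j)$ for $j\neq l$ and $\{j,l\}\ne\{0,1\}$. Let $\mathcal A_k$ be the space of matrices whose $(b,b+\nu)$ entry

- vanishes for all but finitely many $\nu$, and
- is a polynomial in $\alpha$, $b$ and the $u_{jl}$, of degree at most $k$ in the $u_{jl}$.

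Then $\mathcal A_k\mathcal A_l\subset\mathcal A_{k+l}$ and $\partial_j\mathcal A_k\subset\mathcal A_{k+1}$. For $j\ge1$ we have $A_j\in\mathcal A_1$.

**Lemma 6.** *There are formal series $G=1+\sum_{k\ge1}N^{-k}G_k$ and $\Lambda_j=\sum_{k\ge0}N^{-k}\Lambda_{j,k}$, with $G_k\in\mathcal A_k$ and block-diagonal $\Lambda_{j,k}\in\mathcal A_{k+1}$, such that*
$$G(\partial_j-NH_j-A_j)G^{-1}=\partial_j-NH_j-\Lambda_j.\tag{9}$$
*The term $\Lambda_{j,0}$ is the block-diagonal part of $A_j$. The same holds for $j=0$, except that the entries of $\Lambda_{0,k}$ may also contain one factor $(1-r)^{-1}$.*

*Proof.* Suppose the operators with $j\ge1$ have been made block diagonal at all orders before $N^{-k}$. Let $O_j\in\mathcal A_{k+1}$ be the off-block part of the coefficient of $N^{-k}$ in the transformed $A_j$. The off-block part of the commutation relations at order $N^{1-k}$ is
$$[H_j,O_l]=[H_l,O_j].$$
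On an entry whose row and column blocks differ by $\delta\ne0$, this says $\delta_jO_l=\delta_lO_j$. Define $X\in\mathcal A_{k+1}$ to be $\sum_l\delta_lO_l/|\delta|^2$ on such entries and zero elsewhere. Then $O_j=[H_j,X]$, and conjugation by $1+N^{-k-1}X$ removes every $O_j$. It also preserves the degree bounds. Iterating defines $G$.

The transformed operator with $j=0$ commutes with the others. If $O$ were its first off-block coefficient, we would get $[H_l,O]=0$ for all $l\ge1$, and so $O=0$. Finally, $\Lambda_{j,0}=A_j+[G_1,H_j]$, and this commutator has no block-diagonal part. ∎

A superscript $[K]$ denotes truncation after order $K$. Put $y=G^{[K]}Q$. Then
$$\partial_jy=(NH_j+\Lambda_j^{[K]})y+E_jQ,\qquad Q=(G^{-1})^{[K]}y+O(N^{C-K}),\tag{10}$$
where $E_j$ is a finite sum of terms in $N^{-k}\mathcal A_{k+1}$ with $k\ge K$. For $j=0$ one factor $(1-r)^{-1}$ is again allowed.

In this section and the next, estimates concern fixed components and are locally uniform on $U$. Exponents denoted $C$ do not depend on $K$.

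**Lemma 7.** *Fix a block $h$, a real number $\sigma$, and $r\in[0,1]$ if the extra point is present. Let $\tilde Q$ be $Q_h$ plus a fixed finite linear combination of components from other blocks. If $K$ is large enough, the following are equivalent as $N\to\infty$, and the limits agree:*

1. *$N^{-\sigma}z^{-Nh}\tilde Q$ converges as a distribution on $U$;*
2. *$u:=N^{-\sigma}z^{-Nh}y_h$ converges locally uniformly on $U$.*

*Proof.* Let $h'\ne h$, and choose $j$ with $h'_j\ne h_j$. The vector $v=z^{-Nh}y_{h'}$ satisfies
$$N(h'_j-h_j)v=(\partial_j-\Lambda_j^{[K]})v+O(N^{C-K}).$$
Integrate by parts $K$ times. This gives $\int\chi v=O(N^{C-K})$ for test functions $\chi$ with fixed support and bounded derivatives. By (10), $N^{-\sigma}z^{-Nh}\tilde Q$ therefore equals $(1+O(1/N))u$ plus a term that tends to zero as a distribution. So 2 implies 1.

Conversely, (10) gives $\partial_ju=O(|u|)+o(1)$. On a small ball about any point $z^*$, Gronwall's inequality gives $|u-u(z^*)|\le\frac14|u(z^*)|+o(1)$. Testing 1 against a probability density in this ball shows that $u(z^*)$ is bounded. Hence $u$ is locally bounded and equicontinuous, and 1 identifies every subsequential limit. ∎

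## 6. The amplitudes

Let $n\ge1$ and $a,b\in\mathbb Z^n$ with $a_j+b_j\ge0$. Using principal branches, put
$$M_{a,b}=\mathbb E\prod_j\Phi(z_j)^{a_j}\overline{\Phi(z_j)}^{\,b_j}=z^{-Nb}Q_b,\qquad W_{a,b}=\prod_{j\ne l}(1-z_j/z_l)^{-\alpha a_jb_l}.$$
We say that $(a,b)$ has *amplitude* $\mathfrak a$ if $N^{-\alpha a\cdot b}M_{a,b}\to\mathfrak aW_{a,b}$ as distributions on $U$. By conjugation, $(b,a)$ then has amplitude $\bar{\mathfrak a}$.

**Lemma 8.** *If $a_j,b_j\ge0$ and $a_jb_j=0$ for all $j$, then $(a,b)$ has amplitude $1$.*

*Proof.* Let the list $X$ contain $a_j$ copies of each $z_j$, and let $Y$ contain $b_j$ copies. The dual Cauchy identity and (4) give
$$\mathbb E\prod_jZ(z_j)^{a_j}\overline{Z(z_j)}^{\,b_j}=\sum_{\ell(\lambda)\le N}\mathcal N_\lambda\frac{c'_\lambda}{c_\lambda}P^{(\kappa)}_{\lambda'}(X)P^{(\kappa)}_{\lambda'}(\bar Y).\tag{11}$$
Only partitions with at most $\sum a_j$ columns contribute. A column of length $\ell$ contributes at most $\prod_{k=0}^{\ell-1}(1+\frac1{k+\alpha})=1+\ell/\alpha$ to $\mathcal N_\lambda$. Thus $\mathcal N_\lambda$ is bounded by a polynomial in $|\lambda|$, uniformly in $N$. For fixed $\lambda$ it tends to $1$.

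The lists $X$ and $Y$ share no variable, so each Fourier coefficient of (11) involves a single value of $|\lambda|$. By positivity and the second identity in (3), these coefficients grow at most polynomially, uniformly in $N$. They converge to the coefficients of $\prod(1-z_j\bar z_l)^{-\alpha a_jb_l}$. Hence (11) converges to $W_{a,b}$ as a distribution on $U$.

On $\mathbb T$ we have $Z=\Phi-\eta\Psi$ and $\bar Z=z^{-N}(\Psi-\bar\eta\Phi)$. Expand and average over $\eta$. Then (11) becomes $z^{-Nb}\tilde Q$, where $\tilde Q$ is $Q_b$ plus a fixed combination of other components. Apply Lemma 7 first to $\tilde Q$ and then to $Q_b$. ∎

The next lemma lowers one exponent. The resulting factor does not depend on the other points.

**Lemma 9.** *Let $a_j+b_j\ge0$ for all $j$. If $(a+e_1,b)$ has amplitude $\mathfrak a$, then $(a,b)$ has amplitude $c(a_1,b_1)\mathfrak a$. The real number $c(a_1,b_1)$ depends only on $a_1$, $b_1$ and $\beta$, and not on $n$.*

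*Proof.* Add the extra point and consider the block $h=b$. Label its components $+$ for $b_0=0$ and $-$ for $b_0=1$. Then
$$z^{-Nb}Q_h=(M_{a+e_1,b},\,M_{a+e_1,b})\ \text{ at }r=1,\qquad z^{-Nb}Q_h=(M_{a,b},\,0)\ \text{ at }r=0.$$
Put
$$\omega(r)=\prod_{l\ge2}(1-rz_1/z_l)^{-\alpha b_l},\qquad v=\frac{N^{-\alpha(a+e_1)\cdot b}z^{-Nb}y_h}{\omega(r)W_{a,b}}.$$
Since $\omega(1)W_{a,b}=W_{a+e_1,b}$, Lemma 7 gives $v\to\mathfrak a(1,1)$ at $r=1$. By the same lemma, it suffices to prove that $N^{\alpha b_1}v\to(c\,\mathfrak a,0)$ at $r=0$, locally uniformly on $U$.

*The radial equation.* Put $r=e^{-t/N}$ and $\nu(t)=1/(N(1-r))$. Then $1/t\le\nu\le1/t+1/N$ and $\nu'=-r\nu^2$. Let $E=\operatorname{diag}(0,1)$.

The matrix $A_{01}$ is block diagonal. On our block, the block-diagonal part of $\alpha\sum_{l\ge2}A_{0l}$ is $r\partial_r\log\omega$ plus a bounded scalar multiple of $E$. So (10) with $j=0$ becomes
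$$\frac{dv}{dt}=-\big(1+O(\tfrac1N)\big)Ev+\alpha\nu\begin{pmatrix}-b_1r&b_1\\(a_1+1)r&-a_1-1\end{pmatrix}v+O\Big(\frac\nu N\Big)v+O(N^{C-K}\nu),\tag{12}$$
where the first error term is a scalar.

The vector $Q$ is a polynomial of degree at most $N$ in $z_0$, so Bernstein's inequality gives $\partial_rv=O(N^C)$. Put $t_0=N^{-D}$ and $t_1=DN\log N$. For a large constant $D$, the vectors $v(t_0)$ and $v(t_1)$ differ from the values at $r=1$ and $r=0$ by $o(N^{-\alpha|b_1|})$. Choose $K$ so that the last error in (12) is $O(N^{-\alpha|b_1|-1}\nu)$. Note that $\int_{t_0}^{t_1}\nu\,dt=O(\log N)$.

*Bounded $t$.* Fix $T\ge1$. On $[t_0,T]$,
$$v'=(S/t-E)v+O\Big(\frac{1+|v|}{Nt}\Big),\qquad S=\alpha\begin{pmatrix}-b_1&b_1\\a_1+1&-a_1-1\end{pmatrix}.$$
The matrix $S$ annihilates $(1,1)$, and its other eigenvalue is $-\alpha(a_1+b_1+1)<0$. Hence $(t/\tau)^S$ is bounded for $0<\tau\le t$. Variation of constants and Gronwall's inequality give $v(T)\to\mathfrak aV(T)$, where $V$ is the unique locally bounded solution of
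$$V(t)=(1,1)^{\mathsf T}-\int_0^t(t/\tau)^SEV(\tau)\,d\tau.$$
The function $V$ is real and depends only on $a_1,b_1,\beta$.

*Large $t$.* On $[T,t_1]$ put $u=\nu^{-\alpha b_1}v$. This removes the upper left entry of the matrix in (12), leaving
$$u_+'=O(\nu)u_-+O(\nu/N)(1+|u|),\qquad u_-'=-u_-+O(\nu)(1+|u|).$$
Let $\mu=1+\max_{[T,t_1]}|u|$. Integrate the second equation and then the first. With $C$ independent of $T$,
$$|u_-(t)|\le e^{T-t}|u_-(T)|+C\mu\,\nu(t),\qquad|u_+(t)-u_+(T)|\le C\mu\Big(\frac1T+\frac{\log N}N\Big).\tag{13}$$
For one sufficiently large $T$, this gives $\mu\le C(1+|u(T)|)$, which is bounded as $N\to\infty$. The same bound on $\mu$ then holds for all larger $T$. Hence $u_-(t_1)\to0$ and
$$\limsup_{N\to\infty}\big|u_+(t_1)-\mathfrak aT^{\alpha b_1}V_+(T)\big|\le C/T.$$

The estimates (13) also apply to $V$, with $\nu=1/t$ and without the terms involving $N$. They show that $c=\lim_{T\to\infty}T^{\alpha b_1}V_+(T)$ exists. Thus $u(t_1)\to(c\,\mathfrak a,0)$. Since $\nu(t_1)\sim1/N$, the lemma follows. ∎

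**Proposition 10.** *For every $m\in\mathbb Z^n$, the pair $(-m,m)$ has amplitude $\prod_jd_{|m_j|}$.*

*Proof.* Start from $a_j=\max(-m_j,0)$ and $b_j=\max(m_j,0)$, which has amplitude $1$ by Lemma 8. If $m_j>0$, use Lemma 9 to lower $a_j$ from $0$ to $-m_j$. If $m_j<0$, use its conjugate to lower $b_j$ from $0$ to $m_j$. This shows that $(-m,m)$ has amplitude $\prod_j\tilde d_{|m_j|}$, where $\tilde d_k=\prod_{i=1}^kc(-i,k)$.

These numbers do not depend on $n$, so we may compute them with $n=1$. In that case $M_{-k,k}$ is constant on $\mathbb T$, and $\tilde d_k=\lim N^{\alpha k^2}M_{-k,k}$.

Let $k\ge1$. Multiply the second identity in (2) by $\bar\eta^k$, take expectations, and compare coefficients of $z^{kN}$. Since $\mathbb E[w_i\mid\zeta]=1/N$,
$$M_{-k,k}=\frac1N\,\mathbb E\big[\bar\eta^k\,\overline{p_{kN}(\zeta)}\big].$$
The leading coefficient of $Z$ gives $\bar\eta=(-1)^{N-1}\prod\zeta_i$. Moreover $(\prod\zeta_i)^k=P^{(\alpha)}_{(k^N)}(\zeta)$, which has norm one. By orthogonality, only the rectangle $(k^N)$ survives in (5). Since $c'_{(k^N)}=\prod_{j=1}^k\prod_{i=0}^{N-1}(i+j\alpha)$, we obtain
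$$M_{-k,k}=\prod_{j=1}^k\prod_{i=1}^{N-1}\frac{i-(j-1)\alpha}{i+j\alpha}=d_k\prod_{j=1}^k\frac{\Gamma(N-(j-1)\alpha)}{\Gamma(N+j\alpha)}$$
for large $N$. The last product is asymptotic to $N^{-\alpha k^2}$, so $\tilde d_k=d_k$. ∎

## 7. Proof of Theorem 1

Take $s=0$ and no extra point.

**Step 1: the scaling limit.** The functions $Q_m(e^{ix_1/N},\dots,e^{ix_n/N})$ are bounded by $1$. By (7) they are locally equicontinuous off the diagonals. Along a subsequence they all converge locally uniformly, to functions $q_m$ satisfying
$$\partial_{x_j}q_m=im_jq_m+\alpha\sum_{l\ne j}\frac{m_jm_l\,(2q_m-q_{m+e_j-e_l}-q_{m-e_j+e_l})}{x_j-x_l}.$$
By Proposition 4, $q_m=O(\langle m\rangle^{-p})$ for every $p$, uniformly when $R=R(x)$ is bounded below. The system gives the same bound for all derivatives.

By (C), counts in bounded intervals have bounded moments of every order. So the rescaled correlation measures converge to those of Sine$_\beta$. Now (6) gives
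$$(2\pi)^n\rho_n=\sum_{m\in\mathcal L}q_m,\tag{14}$$
and in particular $\rho_n$ is smooth off the diagonals.

**Step 2: normal form.** Let $\mathcal E=\sum x_j\partial_{x_j}$ and $\Xi=\operatorname{diag}(m\cdot x)$. Then $\mathcal Eq=(i\Xi+\mathsf A)q$, where
$$(\mathsf Aq)_m=-\alpha|m|^2q_m-\alpha\sum_{j\ne l}m_jm_l\,q_{m+e_j-e_l}.$$
At $z=e^{ix/N}$ we have $u_{jl}/N\to1/(i(x_l-x_j))$. Hence $N^{-k}G_k\to g_k\in\mathcal B_k$. Here $\mathcal B_k$ is defined like $\mathcal A_k$, but with entries homogeneous of degree $k$ in the variables $1/(x_j-x_l)$.

Take this limit in each coefficient of (9), multiply by $ix_j$, and sum over $j$. For the formal series $g=\sum g_k$ we get
$$\mathcal Eg+g(i\Xi+\mathsf A)=\Big(i\Xi+\sum_{k\ge0}\ell_k\Big)g,$$
with $\ell_k$ diagonal and homogeneous of degree $-k$ in $x$. The diagonal part in degree $-k$ reads
$$\operatorname{diag}(g_k\mathsf A-kg_k)=\sum_{j\le k}\ell_j\operatorname{diag}(g_{k-j}).$$
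Thus $\ell_0=-\alpha\operatorname{diag}(|m|^2)$, and $\ell_k\in\mathcal B_k$ by induction. The series $\tilde g=\exp(\sum_{k\ge1}\ell_k/k)\,g$ has $k$-th term in $\mathcal B_k$ and satisfies
$$\mathcal E\tilde g+\tilde g(i\Xi+\mathsf A)=(i\Xi+\ell_0)\tilde g.\tag{15}$$

**Step 3: integration along rays.** Take a large integer $K'\ge K+2$ and put $Y=\tilde g^{[K']}q$. By (15),
$$(\mathcal E-i\Xi-\ell_0)Y=\big(\tilde g_{K'}\mathsf A-(K'+\ell_0)\tilde g_{K'}\big)q.$$
Consequently, uniformly in $m$, $x$ and $t\ge1/R$,
$$\frac d{dt}\Big[t^{\alpha|m|^2}e^{-itm\cdot x}Y_m(tx)\Big]=O\big(\langle m\rangle^{-p}\,t^{\alpha|m|^2-1}(tR)^{-K'}\big).\tag{16}$$
Let $R\ge1$. If $\alpha|m|^2\ge K+1$, integrate (16) over $[1/R,1]$, using $(tR)^{-K'}\le(tR)^{-K}$ and $Y_m(x/R)=O(\langle m\rangle^{-p})$. This gives
$$Y_m(x)=O(\langle m\rangle^{-p}R^{-K}).$$
For each of the finitely many other $m$, the bracket in (16) has a limit $C_m(x)$ as $t\to\infty$. Integrating over $[1,\infty)$ gives
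$$Y_m(x)=e^{im\cdot x}C_m(x)+O(R^{-K}).$$

**Step 4: identification of $C_m$.** Fix such an $m$, and fix $x$. Constants in this step may depend on both. Choose $\tau>0$ with $\tau\max|x_j-x_l|<\pi$. Let $y=G^{[K']}Q$, and for $1\le t\le\tau N$ define
$$\Theta_N(t)=\frac{N^{\alpha|m|^2}z^{-Nm}y_m(z)}{W_{-m,m}(z)}\quad\text{at }z=e^{itx/N}.$$
For $K'$ large, Proposition 10 and Lemma 7 give $\Theta_N(\tau N)\to\prod d_{|m_j|}$.

Along this path $u_{jl}=O(N/t)$. Also $N^{-\alpha|m|^2}W_{-m,m}(z)\asymp t^{-\alpha|m|^2}$, and for fixed $t$ this quantity tends to $W_m(tx)$. By the formula for $A_{jl}$, the diagonal entry of $\Lambda_{j,0}$ at $m$ is exactly $\partial_j\log W_{-m,m}$. Since all components of $Q$ are bounded by $1$, (10) gives
$$\Theta_N'=O(t^{-2})\Theta_N+O(t^{\alpha|m|^2-K'-1})=O(t^{-2})(1+|\Theta_N|).$$
Hence $\Theta_N(t)=\Theta_N(\tau N)+O(1/t)$. Letting $N\to\infty$ along the subsequence,
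$$\frac{e^{-itm\cdot x}(g^{[K']}q)_m(tx)}{W_m(tx)}=\prod_jd_{|m_j|}+O(1/t).$$
We have $Y_m(tx)=(1+O(1/t))(g^{[K']}q)_m(tx)+O(t^{-K'})$ and $W_m(tx)=t^{-\alpha|m|^2}W_m(x)$. Letting $t\to\infty$ yields
$$C_m(x)=W_m(x)\prod_jd_{|m_j|}.$$

**Step 5: summation.** Write $\tilde g^{-1}=\sum f_k$ with $f_k\in\mathcal B_k$. Let $T_{m,k}$ be the sum of the entries in column $m$ of $f_k$. It has the polynomial form stated in the theorem, and $T_{m,k}=O(\langle m\rangle^{C_k}R^{-k})$.

The $m$-th component of $q-\sum_{k\le K'}f_kY$ is $O(\langle m\rangle^{-p}R^{-K'})$. Inserting Steps 3 and 4 into (14) gives
$$(2\pi)^n\rho_n=\sum_{\alpha|m|^2<K+1}\Big(\prod_jd_{|m_j|}\Big)e^{im\cdot x}W_m\sum_{k\le K'}T_{m,k}+O(R^{-K}).$$

It remains to discard the surplus terms. The identity
$$\log(1+y^2/R^2)=2\int_0^\infty(1-\cos uy)\,e^{-Ru}\,\frac{du}u$$
and $\sum m_j=0$ imply $\sum_{j,l}m_jm_l\log(R^2+(x_j-x_l)^2)\le0$. For $j\ne l$ the logarithm is $2\log|x_j-x_l|+O(1)$. Therefore $W_m(x)=O(R^{-\alpha|m|^2})$ for each fixed $m$. So the terms with $\alpha|m|^2\ge K$ or $k\ge K$ are $O(R^{-K})$, which proves the expansion.

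**Step 6: the coefficients.** Fix $m$, and write $f_k(m')$ for the entries of column $m$ of $f_k$. Then $f_0(m')=\delta_{mm'}$ and $T_{m,k}=\sum_{m'}f_k(m')$. Inverting (15) gives
$$i\big((m-m')\cdot x\big)f_{k+1}(m')=(k+\alpha|m|^2)f_k(m')+(\mathsf Af_k)(m').\tag{17}$$
For $m'\ne m$ this determines $f_{k+1}(m')$. For $m'=m$ and $k\ge1$, it determines $f_k(m)$ from the other entries of $f_k$. In particular
$$f_1(m+e_j-e_l)=-\frac{i\alpha(m_j+1)(m_l-1)}{x_j-x_l},\qquad f_1(m)=\alpha\sum_{j\ne l}m_jm_l\,f_1(m+e_j-e_l).$$
Summing these entries gives the stated $T_{m,1}$. ∎

*Proof of Corollary 2.* Take $n=2$ and $x=x_1-x_2>0$. The oscillating terms come from $m=\pm(k,-k)$ and the formula for $T_{m,1}$.

For $m=0$ and $j\ge0$, write $f_k(j,-j)=c_{j,k}(i/x)^k$. The entries at $(-j,j)$ are the conjugates. Then $c_{0,k}=\delta_{0k}$, and (17) reads
$$jc_{j,k+1}=kc_{j,k}+\alpha j^2(c_{j-1,k}-2c_{j,k}+c_{j+1,k}).$$
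The $c_{j,k}$ are real, so odd orders cancel. The recursion gives $\sum_{j\ge1}c_{j,2}=\alpha$ and $\sum_{j\ge1}c_{j,4}=6\alpha(1-\alpha)^2$. Hence $T_{0,2}=-2\alpha/x^2$ and $T_{0,4}=12\alpha(1-\alpha)^2/x^4$. ∎
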